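\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\Hyp}{\mathsf{Hyp}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{Privatizing Any Robust Learner in Polynomial Time\\ with Polylogarithmic Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time, black-box reduction from differentially private learning to outlier-robust learning whose sample overhead, at constant $\eps$, is polylogarithmic. If a class of distributions can be learned robustly in total variation distance from $m$ samples, with explicit densities as hypotheses and error nearly linear in the corruption rate, then it can be learned with $(\eps,\delta)$-differential privacy from $\tilde O(m/\eps)$ samples. No bound on the dimension or on the range of the parameters is needed. The best previous general reduction was quadratic in $m$. The same method turns any estimator of a vector in $\R^d$ that tolerates a constant fraction of corruptions into a private one using $\tilde O((m+\sqrt{md})/\eps)$ samples. Both bounds are optimal in the worst case up to logarithmic factors. The reduction runs the learner on random subsamples whose sampling weights follow a hidden random walk, which we call \emph{influence diffusion}.
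\end{abstract}

\section{Introduction}

Learning a distribution from samples is a basic statistical task, and the samples are often records of individuals. Differential privacy~\cite{DMNS06} limits what the learned distribution reveals about any one record. One would like to know what this protection costs, in samples and in time, when the distribution has many parameters.

Kamath, Li, Singhal and Ullman~\cite{KLSU19} showed that for Gaussians and Boolean product distributions it costs almost nothing: their efficient private learners nearly match the non-private sample complexity. They viewed their method as an efficient way to calibrate noise to the \emph{average} sensitivity of an estimator, and asked how widely it applies. Efficient learners of comparable quality have since been designed one problem at a time, because the efficient generic methods lose polynomial factors.

\begin{quotation}
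\noindent\emph{Example:} Suppose an estimator locates a vector in $\R^d$ to within distance $r$ from $m$ samples. Subsample-and-aggregate~\cite{NRS07} runs it on disjoint blocks and releases a noisy average. Keeping the noise below $r$ takes about $\sqrt d/\eps$ blocks. For the covariance of a $p$-dimensional Gaussian we have $m\approx d\approx p^2$, so this method uses $p^3$ samples where $p^2$ suffice.
\end{quotation}

There is also a generic route from robust estimators to private ones~\cite{AUZ23,HKMN23}. It often gives optimal sample sizes, but it searches over datasets and candidate outputs, and its efficient implementations rely on a suitable convex relaxation of the problem at hand.

In this work we show that oracle access to a robust learner is enough for both efficiency and nearly optimal sample size. Privacy is therefore nearly free for every class that can be learned robustly.

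\subsection{Our Results}

A learner is \emph{$(m,\eta,\alpha)$-robust} if, given $m$ samples of which an adversary has replaced an $\eta$ fraction, it finds a density within total variation distance $\alpha$ of the truth with probability $9/10$. We require that this density can be sampled from and evaluated; see Definition~\ref{def:robust}. Throughout, $\eps\le1$, $\delta,\alpha\le1/2$ and $\eta\ge 1/m$, and $c>0$ is a small absolute constant. The notation $\tilde O(\cdot)$ hides polylogarithmic factors in the parameters, including $1/\delta$. Running times are expected numbers of real-arithmetic operations and oracle calls. Privacy holds for all datasets, whether or not the learner is robust.

\subsubsection{Privately Learning Distributions}

\begin{theorem}[Distribution Learning]\label{thm:learn}
Suppose a class $\mathcal C$ has an $(m,\eta,\alpha)$-robust learner and an $(m',\eta',c\eta)$-robust learner. Then there is an $(\eps,\delta)$-differentially private algorithm that takes
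\[
n=\tilde O\left(\frac{m'+\sqrt{mm'\eta/\eta'}}{\eps}\right)
\]
samples from any $P\in\mathcal C$, runs in time $\poly(n,m)$ with oracle access to the learners, and with probability $3/4$ outputs $\hat P$ with $\dtv(\hat P,P)\le\alpha$.

In particular, suppose that for each small $\alpha$ the class has a learner that uses $m(\alpha)=\tilde O(V/\alpha^{a})$ samples, for a fixed $a$, and tolerates $\eta=\alpha/\polylog(1/\alpha)$. Then $n=\tilde O(V/(\alpha^a\eps))$.
\end{theorem}

The private learner itself tolerates a $c\eta'$ fraction of corruptions, and it is proper if the first learner is. Here are three consequences.
\begin{itemize}
\item \emph{Classes of bounded VC dimension.} If the sets $\{x:P(x)>P'(x)\}$, for $P,P'\in\mathcal C$, have VC dimension $V$, then the minimum-distance estimator~\cite{DL01} is $(O(V/\alpha^2),\Omega(\alpha),\alpha)$-robust, since corruption changes each empirical probability by at most $\eta$. So $\tilde O(V/(\alpha^2\eps))$ samples suffice privately. This covers every $V$-parameter exponential family.
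\item \emph{Gaussians.} The robust learners of~\cite{DKK16,DKK17} give an efficient private learner for unbounded Gaussians in $\R^d$ with $\tilde O(d^2/(\alpha^2\eps))$ samples. For constant $\eps$ this recovers the bounds of~\cite{KLSU19,AL22} up to logarithms, with no privacy argument specific to Gaussians.
\item \emph{Gaussian mixtures.} For fixed $k$, the efficient learner of~\cite{BDJ22} for mixtures of $k$ Gaussians has error $\eta^{\Omega_k(1)}$ and uses $d^{O(k)}\poly_k(1/\eta)$ samples. We obtain an efficient private learner for mixtures of $k$ nondegenerate Gaussians with the same exponent of $d$, and with no assumption on separation, weights or range.
\end{itemize}

\subsubsection{Privately Estimating Parameters}

For Euclidean parameters, no densities are required.

\begin{theorem}[Parameter Estimation]\label{thm:param}
Suppose that, for every $P$ in some class, an estimator given an $\eta$-corruption of $m$ samples from $P$ finds $\theta(P)\in\R^d$ to within Euclidean distance $r$ with probability $9/10$. Then there is an $(\eps,\delta)$-differentially private algorithm that takes
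\[
n=\tilde O\left(\frac{m+\sqrt{md/\eta}}{\eps}\right)
\]
samples, runs in time $\poly(n,d)$ with oracle access to the estimator, and finds $\theta(P)$ to within $O(r)$ with probability $3/4$.
\end{theorem}

\subsubsection{Private Synthetic Samples}

Both theorems follow from a private sampler. Here the learner may aim at any target density $h$ associated with the data distribution $P$. In density estimation, $h$ is the density of $P$.

\begin{theorem}[Private Sampling]\label{thm:sample}
For every $K\ge1$ there is an $(\eps,\delta)$-differentially private algorithm that takes
\[
n=O\left(\frac{m+\sqrt{mK\alpha/\eta}}{\eps}\cdot\log^{11}\frac{mK}{\alpha\delta}\right)
\]
records and runs in time $\poly(n,K,1/\alpha)$ with oracle access to a learner $\cA$. Suppose $\cA$ is $(m,\eta,\alpha)$-robust for $(P,h)$ and the input is a $c\eta$-corruption of a sample from $P$. Then the law of the output is within total variation distance $1/10$ of a mixture of product laws $Q^K$, each satisfying $\dtv(Q,h)=O(\alpha)$.
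\end{theorem}

\subsubsection{Lower Bounds and Comparison to Previous Reductions}

Neither the bound $m/\eps$ nor the bound $\sqrt{md}/\eps$ can be improved in general by more than logarithmic factors (Section~\ref{sec:lb}). For particular classes and small $\eps$ one can do better: the privacy term for Gaussians is only about $d^2/(\alpha\eps)$~\cite{KLSU19,HKMN23}. We have not optimized the exponent $11$ or the running time, and the algorithm is not practical as it stands.

The closest earlier result is due to Afzali, Ashtiani, Bie, Kamath, Liu, Mouzakis and Singhal~\cite{AAB26}, who proved that every learnable class is privately learnable. From an agnostic learner with $m$ samples they obtain a private learner with $\tilde O(m^2/\eps)$ samples. From a realizable learner they need accuracy about $1/m$, which makes the cost cubic at parametric rates. Their assumptions are weaker than ours, since they need neither adaptive robustness nor explicit densities. We follow their plan of generating private synthetic data and then learning from it.

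\subsection{Techniques}

In this overview $\alpha,\eta,\eps$ are constants and we ignore logarithms. The goal is to emit $K\approx m$ synthetic samples from $n\approx m$ records.

\medskip\textbf{First Attempt: Bagging.}
Run the learner on a random subsample of size $m$ and sample from the resulting hypothesis. One record can change the average hypothesis by $m/n$, so composition over $K$ samples calls for $n\approx m\sqrt K$. However, by Parseval's identity a \emph{typical} record changes it by only $\sqrt m/n$, in a suitable Hilbert norm. If every record were typical, $n\approx\sqrt{mK}$ would be enough.

\medskip\textbf{Second Attempt: Downweighting.}
We can lower the sampling weight of each record at a rate equal to its squared influence. No record then stays influential for long, and robustness makes the lost weight harmless. The difficulty is that the influence of one record depends on the others. Deleting record $i$ can change the weight of $j$, which later changes the weights of further records, and so on. For a black-box learner, nothing stops this disturbance from growing.

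\medskip\textbf{Influence Diffusion.}
We control the disturbance by adding correlated noise to the vector $v$ of log-weights. Let $b$ list the derivatives of all orders of the average hypothesis, with higher orders weighted more heavily, and let $G$ be the Gram matrix of the records' contributions to $b$. We give $v_j$ the drift $-G_{jj}/2$, and add Gaussian noise with covariance proportional to $G$. Although $b$ has exponentially many entries, $G$ is a matrix of noise stabilities and can be estimated by sampling.

In the analysis, we imagine publishing a very noisy copy of $b$ in each round. The noise in $v$ can be generated from that copy. Hold the published values fixed, and differentiate with respect to a parameter that gradually deletes record $i$. The derivatives satisfy
\[
\dot b=J\dot v+\phi,\qquad \dot v\ \gets\ \dot v-J^{\top}\dot b+(\text{small noise}),
\]
where $J=\partial b/\partial v$ and $\phi$ is the direct effect of record $i$. This is the least-mean-squares recursion. Its standard potential argument (see e.g.~\cite{CLW96}) gives $\sum_t\|\dot b_t\|^2\lesssim\sum_t\|\phi_t\|^2$, however $J$ varies. So all the indirect effects of a record together are comparable to its direct effect, which the drift keeps logarithmic.

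\medskip\textbf{Connection to Average Sensitivity.}
Privacy is now unconditional, and accuracy requires only that the weights move little on average. Their movement is governed by $\tr G$, the total influence. In this sense the algorithm pays for average sensitivity for any robust learner, which answers the question of~\cite{KLSU19} for approximate differential privacy.

\subsection{Additional Related Work}

\emph{Robustness and Privacy.} The connection goes back to Dwork and Lei~\cite{DL09}. Besides~\cite{AUZ23,HKMN23}, see~\cite{GH22} for the converse direction and~\cite{CSS26} for recent efficient algorithms based on convex relaxations. Several of these works achieve pure differential privacy, which we do not.

\medskip\emph{Black-Box Estimators.} Subsample-and-aggregate was developed in~\cite{NRS07,Smi11,AL22}. Recent work trades its overhead against running time, for scalar statistics~\cite{LRSS25,BLMS26} and for vectors~\cite{AAS26}. Private sampling was introduced in~\cite{RSSS21}. Representing a density by the region under its graph is the idea behind the coupling of Angel and Spinka~\cite{AS19}, which is used in~\cite{AAB26}.

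\medskip\emph{Influence and Privacy Accounting.} Soloff, Barber and Willett~\cite{SBW24} proved that bagging gives any bounded algorithm small average influence. Feldman and Zrnic~\cite{FZ21} discard records whose individual privacy budget is spent, in a setting where a record's charge does not depend on the other records. Non-expansive noisy iterations appear in~\cite{FMTT18}, and Fisher information is used to measure leakage in~\cite{HGM21}. Noisy influences are standard in the analysis of Boolean functions~\cite{OD14}.

\section{Preliminaries}

Write $U\approx_{\eps,\delta}U'$ if $\Pr[U\in E]\le e^\eps\Pr[U'\in E]+\delta$ for every event $E$, and likewise with $U$ and $U'$ exchanged.

\begin{definition}[\cite{DMNS06}]
An algorithm $\mathcal M$ is \emph{$(\eps,\delta)$-differentially private (DP)} if $\mathcal M(X)\approx_{\eps,\delta}\mathcal M(X')$ whenever $X,X'\in\mathcal X^n$ differ in one record.
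\end{definition}

The relation $\approx_{\eps,\delta}$ is preserved by post-processing, and its parameters add under adaptive composition.

\begin{fact}[Subsampling, e.g.~\cite{BBG18}]\label{fact:sub}
Running a $(1,\delta)$-DP algorithm on $N$ records chosen without replacement from $n=\lceil 2N/\eps\rceil$ records is $(\eps,\delta)$-DP.
\end{fact}

\noindent\textbf{Robust Learners.}
Fix a standard Borel space $\mathcal Y$ with a $\sigma$-finite measure $\nu$. A \emph{hypothesis} is a probability density on $\mathcal Y$, given by procedures that sample from it and evaluate it. A learner may be randomized, and returns a hypothesis on every input. An \emph{$\eta$-corruption} of $X\in\mathcal X^m$ is a sequence that differs from $X$ in at most $\eta m$ positions.

\begin{definition}\label{def:robust}
Let $P$ be a distribution on $\mathcal X$ and $h$ a density on $\mathcal Y$. A learner $\cA$ is \emph{$(m,\eta,\alpha)$-robust for $(P,h)$} if there is a measurable function $\mathrm{fail}$ with $\E_{X\sim P^m}[\mathrm{fail}(X)]\le1/10$ such that
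\[
\Pr[\dtv(\cA(X'),h)>\alpha]\le \mathrm{fail}(X)\quad\text{for every $\eta$-corruption $X'$ of $X$.}
\]
It is robust for a class if this holds for every $P$ in the class, with $h$ the density of $P$.
\end{definition}

This is the usual strong contamination model, in which the adversary sees the sample.

\medskip\noindent\textbf{Tail Bounds.}

\begin{fact}\label{fact:tails}
Let $L\ge1$.
\begin{enumerate}
\item[(a)] Suppose that each $U_t$ is, given the past, a centered Gaussian with variance $\sigma_t^2$. For fixed $\kappa>0$, with probability $1-e^{-L}$ we have $\sum_{s\le t}U_s\le\frac\kappa2\sum_{s\le t}\sigma_s^2+L/\kappa$ for all $t$.
\item[(b)] A centered Gaussian vector $\zeta$ satisfies $\|\zeta\|^2\le5L\,\E\|\zeta\|^2$ with probability $1-e^{-L}$.
\item[(c)] If $U$ is hypergeometric or a sum of independent bits, and $a\ge6\,\E U$, then $\Pr[U\ge a]\le2^{-a}$.
\end{enumerate}
\end{fact}
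Part (a) is the maximal inequality for the exponential martingale, (b) follows from~\cite{LM00}, and (c) is a Chernoff bound.

\section{A Private Sampler}

We first build a $(1,\delta)$-DP sampler on $N$ records. For a large absolute constant $c_0$, set
\begin{gather*}
L=\Big\lceil c_0\log\frac{mK}{\alpha\delta}\Big\rceil,\qquad M=Lm,\qquad
q=L^{-10}\min\Big\{1,\sqrt{\frac{\eta M}{\alpha K}}\Big\},\qquad N=\Big\lceil\frac{4M}{q}\Big\rceil,\\
C=L^9,\qquad \rho=2Cq\le\frac2L,\qquad \gamma=L^{-8},\qquad T=100KL^8,\qquad \sigma=\frac1{LT}.
\end{gather*}
Since $\eta\ge1/m$, we have $N\le5L^{11}m\sqrt K$. So we may assume that $L$ exceeds any absolute constant, and that $L,N,T,1/\alpha,1/\delta$ are all at most $e^{L/100}$. We use this without comment.

\subsection{The Bagged Hypothesis}

We begin by making the learner accurate in expectation.

\begin{lemma}\label{lem:amp}
There is a learner $\cA^*$ on $M$ samples, running in time $\poly(M,1/\alpha)$ with oracle access to $\cA$, with the following property. If $\cA$ is $(m,\eta,\alpha)$-robust for $(P,h)$, then there is a function $\mathrm{err}$ with $\E_{X\sim P^M}[\mathrm{err}(X)]\le5\alpha$ such that $\E\,\dtv(\cA^*(X'),h)\le \mathrm{err}(X)$ for every $(\eta/10)$-corruption $X'$ of $X$.
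\end{lemma}
\begin{proof}
Run $\cA$ on $L$ disjoint blocks. Estimate all pairwise distances to within $\alpha/2$, with total failure probability $e^{-L}$, using $\dtv(g,g')=\E_{y\sim g}(1-g'(y)/g(y))_+$. Return a hypothesis whose estimated distance to more than half of the hypotheses is at most $5\alpha/2$, or the first hypothesis if there is none.

At most $L/10$ blocks have more than $\eta m$ corruptions. Given $X$, the number of other blocks with error above $\alpha$ is dominated by a sum $U$ of $L$ independent bits, whose means are the values of $\min\{1,\mathrm{fail}\}$ on the clean blocks. If $U<0.3L$ and the estimates are accurate, a majority of the hypotheses are $\alpha$-accurate and the output is $4\alpha$-accurate. So we can take $\mathrm{err}(X)=4\alpha+e^{-L}+\Pr[U\ge0.3L\mid X]$. Averaged over $X$, the variable $U$ is binomial with mean at most $L/10$, and $\Pr[U\ge 0.3L]\le e^{-0.08L}$.
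\end{proof}

Fix a dataset of $N$ records. For $S\subseteq[N]$, let $\Hyp(S)$ be the output of $\cA^*$ on the records indexed by a uniformly random sequence of $M$ distinct elements of $S$. If $|S|<M$, let it be a fixed hypothesis. On $\Omega=\mathcal Y\times(0,\infty)$, with the product of $\nu$ and Lebesgue measure, define
\[
f(S)(y,z)=\Pr_{g\sim\Hyp(S)}[z\le g(y)].
\]
Then $0\le f(S)\le1$ and $\int f(S)=1$, so $\|f(S)\|\le1$ in $L^2(\Omega)$. Let $\mathcal H\subseteq L^2(\Omega)$ be the finite-dimensional span of these functions.

For $p\in[0,q]^N$, let $\mu_p$ be the law of the set that contains each $j$ independently with probability $p_j$. The \emph{bagged hypothesis} is the multilinear polynomial $F(p)=\E_{S\sim\mu_p}f(S)$. We write $\Var_p(f)=\E\|f(S)-F(p)\|^2\le1$.

\subsection{The Influence Matrix}

For $I\subseteq[N]$, let $\partial^I$ denote the mixed partial derivative in the variables $(p_j)_{j\in I}$, and put
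\[
b_I(p)=C^{|I|/2}\Big(\prod_{j\in I}p_j\Big)\,\partial^IF(p).
\]
The vector $b=(b_I)_I$ lies in the Euclidean space $\mathcal F=\bigoplus_{I\subseteq[N]}\mathcal H$, and $b_\emptyset=F$. Define linear maps on $\mathcal F$ by
\[
(\Pi_jx)_I=\mathbf 1[j\in I]\,x_I,\qquad (A_jx)_I=\mathbf 1[j\notin I]\,x_{I\cup\{j\}}.
\]
The \emph{influence matrix} $G=G(p)$ is the $N\times N$ Gram matrix $G_{jl}=\langle A_jb,A_lb\rangle$. Note that $G_{jj}=\|A_jb\|^2=\|\Pi_jb\|^2$. Let $D_jf(S)=f(S\cup\{j\})-f(S\setminus\{j\})$ and $\rho_k=Cp_k/(1-p_k)\le\rho$.

\begin{lemma}\label{lem:fourier}
For every $p\in[0,q]^N$ the following hold.
\begin{enumerate}
\item[(a)] $p_j\,\partial b/\partial p_j=\Pi_jb+C^{-1/2}A_jb$, and the two terms are orthogonal.
\item[(b)] $\tr G\le\rho\Var_p(f)$.
\item[(c)] $\sum_{I\ni j,\ |I|>k}\|b_I\|^2\le2Cp_j^2\rho^k$ for all integers $k\ge0$. In particular, $G_{jj}\le2Cp_j^2$.
\item[(d)] $G_{jl}=Cp_jp_l\,\E\langle D_jf(S),D_lf(S')\rangle$. Here $S\sim\mu_p$, and independently for each $k$, the set $S'$ copies the membership of $k$ from $S$ with probability $\rho_k$ and redraws it otherwise.
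\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds because $\partial^IF$ does not depend on $p_j$ when $j\in I$. For the rest we may assume, by continuity, that all $p_j>0$. The $p$-biased Fourier coefficients of $f$ are $\hat f(I)=\prod_{k\in I}\sqrt{p_k(1-p_k)}\cdot\partial^IF(p)$; see~\cite[Chapter 8]{OD14}. Writing $\rho_I=\prod_{k\in I}\rho_k$, we get
\[
b_I=\sqrt{\rho_I}\,\hat f(I),\qquad (A_jb)_I=\sqrt C\,p_j\sqrt{\rho_I}\;\widehat{D_jf}(I).
\]
Since $k\rho^k\le\rho$, Parseval's identity gives $\tr G=\sum_I|I|\,\|b_I\|^2\le\rho\Var_p(f)$. Part (c) follows from Parseval's identity for $D_jf$, as $\|D_jf(S)\|^2\le2$. Part (d) is the noise stability formula $\E\langle g(S),g'(S')\rangle=\sum_I\rho_I\langle\hat g(I),\hat g'(I)\rangle$.
\end{proof}

\subsection{The Algorithm}

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm 1: Influence Diffusion.}\\
\textbf{Input:} $N$ records. \quad\textbf{Output:} $K$ points of $\mathcal Y$, or $\bot$.

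\smallskip
Let $v_1=0\in\R^N$. For $t=1,\dots,T$:
\begin{enumerate}
\item Let $p_{t,j}=q\exp(v_{t,j})$ for all $j$, and let $G_t=G(p_t)$.
\item Repeat the following a $\mathrm{Poisson}(\gamma)$ number of times. Draw independent hypotheses $g_0,\dots,g_{2L}$, each from $\Hyp(S)$ for a fresh $S\sim\mu_{p_t}$. Draw $y\sim g_0$, and $z$ uniformly from $(0,g_0(y))$. \emph{Keep} $(y,z)$ if $z\le g_k(y)$ for at least $L$ indices $k\in[2L]$.
\item Draw $w_t\sim\cN(0,\,L^{-3}G_t+\sigma^2\mathbb I)$, and for all $j$ set
\[
v_{t+1,j}=\min\Big\{0,\ v_{t,j}+\tfrac1T-\tfrac12G_{t,jj}+w_{t,j}\Big\}.
\]
\end{enumerate}
If fewer than $K$ points were kept, return $\bot$. Otherwise return the $y$-coordinates of a uniformly random sequence of $K$ of the kept points, drawn without replacement.
\end{minipage}}
\end{center}

Let $u_t=F(p_t)$. A proposal $(y,z)$ has density $u_t$. So, given $v_t$, the set $O_t$ of points kept in round $t$ is a Poisson process on $\Omega$ with intensity $\psi(u_t)$, where
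\[
\psi(u)=\gamma u\beta(u),\qquad\beta(u)=\Pr[\mathrm{Bin}(2L,u)\ge L].
\]
Markov's inequality, a union bound, and the identity $u\beta'(u)=L\Pr[\mathrm{Bin}(2L,u)=L]$ give
\begin{equation}\label{eq:psi}
\beta(u)\le\min\{2u,(4u)^L\},\qquad1-\beta(u)\le2(1-u),\qquad0\le u\psi'(u)\le(L+1)\psi(u).
\end{equation}

We analyze Algorithm 1 with exact matrices $G_t$. The next lemma shows that estimates suffice.

\begin{lemma}\label{lem:mc}
There is an algorithm running in time $\poly(N,T,1/\alpha)$ whose output, on every dataset, is $\approx_{0.01,\,e^{-L/2}}$ that of Algorithm 1.
\end{lemma}
\begin{proof}
Draw $g\sim\Hyp(S)$ and $g'\sim\Hyp(S')$ independently, and draw $(y,z)$ uniformly from under the graph of $g$. Then $\Pr[z\le g'(y)]=\langle f(S),f(S')\rangle$. By Lemma~\ref{lem:fourier}(d), each entry of $G_t$ is therefore the mean of a bounded variable that we can sample.

In each round, use fresh samples to form a symmetric estimate of $G_t$ whose entries are all accurate to $\tau\sigma^2/N$ with probability $1-e^{-L}$, for a $\tau$ chosen below. Use this estimate in Step 3, replacing it by $0$ if the covariance is not positive definite. The exact covariance is at least $\sigma^2\mathbb I$. So, after whitening, an accurate estimate changes the mean and covariance of the Gaussian update by at most $\tau$, in Euclidean and operator norm. The log density ratio at a whitened point $x$ is then $O(\tau(N+\|x\|^2))$ in absolute value. By Fact~\ref{fact:tails}(b), this is $O(\tau NL)$ with probability $1-e^{-L}$ under either law. Taking $\tau$ to be a small constant times $1/(NLT)$ makes the two updates $\approx_{0.01/T,\,O(e^{-L})}$. Step 2 is unchanged, and the lemma follows by composition.
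\end{proof}

\section{Privacy Analysis}

\begin{theorem}\label{thm:priv}
For every learner $\cA$, Algorithm 1 is $(0.2,\,O(e^{-L/3}))$-DP.
\end{theorem}

\subsection{Deleting a Record Gradually}

Fix any dataset and an index $i$. For $\lambda\in[0,1]$, modify Step 1 by setting $p_{t,i}=\lambda q\exp(v_{t,i})$. At $\lambda=1$ this is Algorithm 1. At $\lambda=0$, neither $F(p_t)$ nor $G(p_t)$ depends on record $i$, so the law of the output does not depend on it either. It suffices to compare these two cases.

Let $b_t=b(p_t)$. Draw a standard Gaussian $Z_t\in\mathcal F$ and an independent $\xi_t\sim\cN(0,\sigma^2\mathbb I)$, and put $Y_t=b_t+L^3Z_t$. The vector $(C^{-1/2}\langle A_jb_t,Y_t-b_t\rangle)_j$ has covariance $L^{-3}G_t$. So we can realize Step 3 as
\begin{equation}\label{eq:update}
v_{t+1,j}=\min\Big\{0,\ v_{t,j}+\tfrac1T-\tfrac12\|\Pi_jb_t\|^2+C^{-1/2}\langle A_jb_t,\,Y_t-b_t\rangle+\xi_{t,j}\Big\}.
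\end{equation}
Call $(Y_t,\xi_t,O_t)_{t\le T}$ the \emph{transcript}, and let $\mathbb P_\lambda$ be its law. By~\eqref{eq:update}, $v_t$, $b_t$ and $u_t$ are determined by $\lambda$ and the transcript before round $t$. With respect to a measure that does not depend on $\lambda$, the transcript has density
\begin{equation}\label{eq:density}
\pi_\lambda=\prod_{t=1}^T\Big[\exp\Big(-\frac{\|Y_t-b_t\|^2}{2L^6}-\int\psi(u_t)\Big)\prod_{\omega\in O_t}\psi(u_t(\omega))\Big].
\end{equation}

For a fixed transcript, all these quantities are finite compositions of smooth maps and $\min\{0,\cdot\}$. Hence they are Lipschitz in $\lambda\in[0,1]$ and have right derivatives. \emph{A dot denotes the right derivative in $\lambda$ with the transcript held fixed.} The support of $\pi_\lambda$ is the same for all $\lambda>0$. Until Section~\ref{sec:together} we fix $\lambda\in(0,1)$ and work under $\mathbb P_\lambda$.

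Let $J_t:\R^N\to\mathcal F$ be the linear map with columns $J_{t,j}=\Pi_jb_t+C^{-1/2}A_jb_t$. By Lemma~\ref{lem:fourier}(a,b),
\begin{equation}\label{eq:bdot}
\dot b_t=J_t\dot v_t+\phi_t,\quad\text{where }\phi_t=J_{t,i}/\lambda,\qquad\text{and}\qquad\|J_t\|^2\le2\tr G_t\le\tfrac14.
\end{equation}
Our bounds are stated in terms of
\[
B=B(\lambda)=4\min\{T,\ 2L/\lambda^2\}\ge4 .
\]

\subsection{The Direct Effect of a Record}

\begin{lemma}\label{lem:direct}
We always have $\|\phi_t\|\le1$. With probability $1-O(Te^{-L})$, we have $\sum_t\|\phi_t\|^2\le B/4$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:fourier}(a,c), $\|\phi_t\|^2\le2G_{t,ii}/\lambda^2$ and $G_{t,ii}\le\frac12\lambda^2e^{2v_{t,i}}$. Since $v_{t,i}\le0$, the first claim follows. It remains to show that $\sum_tG_{t,ii}\le L$.

Let $\Lambda_t=\sum_{s<t}G_{s,ii}$. With the stated probability, all $|\xi_{t,i}|\le1/(2T)$, and Fact~\ref{fact:tails}(a) with $\kappa=L$ bounds the sum of the other noise terms before round $t$ by $\Lambda_t/(2L^2)+1$. Taking the minimum with $0$ only lowers $v_{t,i}$, so
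\[
v_{t,i}\le\tfrac32-\tfrac12\Lambda_t+\Lambda_t/(2L^2)+1\le3-\Lambda_t/4 .
\]
Each increment of $\Lambda_t$ is at most $1$. Once $\Lambda_t\ge L/2$, each is at most $e^{6-L/4}\le1/T$. Therefore $\Lambda_{T+1}\le L/2+2\le L$.
\end{proof}

\subsection{The Indirect Effects}

The next lemma is the main step of the proof.

\begin{lemma}\label{lem:indirect}
We have $\E\sum_t\|\dot b_t\|^2=O(T)$. Moreover, with probability $1-O(Te^{-L})$,
\[
\max_t\|\dot v_t\|^2\le B\qquad\text{and}\qquad\sum_t\|\dot b_t\|^2\le2B.
\]
\end{lemma}
\begin{proof}
The second argument of the minimum in~\eqref{eq:update} has derivative
\[
\dot v_{t,j}-\langle\Pi_jb_t,\dot b_t\rangle-C^{-1/2}\langle A_jb_t,\dot b_t\rangle+C^{-1/2}\langle A_j\dot b_t,Y_t-b_t\rangle .
\]
As a vector this is $x_t+\zeta_t$, where
\[
x_t=\dot v_t-J_t^\top\dot b_t,\qquad\zeta_{t,j}=L^{-3/2}\langle A_j\dot b_t,Z_t\rangle .
\]
Since $\min\{0,\cdot\}$ is $1$-Lipschitz, $\|\dot v_{t+1}\|\le\|x_t+\zeta_t\|$. By~\eqref{eq:bdot},
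\begin{equation}\label{eq:lms}
\|x_t\|^2=\|\dot v_t\|^2-2\langle\dot b_t-\phi_t,\dot b_t\rangle+\|J_t^\top\dot b_t\|^2\le\|\dot v_t\|^2-\tfrac34\|\dot b_t\|^2+\|\phi_t\|^2 .
\end{equation}
Hence
\begin{equation}\label{eq:step}
\|\dot v_{t+1}\|^2+\tfrac34\|\dot b_t\|^2\le\|\dot v_t\|^2+\|\phi_t\|^2+2\langle x_t,\zeta_t\rangle+\|\zeta_t\|^2 .
\end{equation}

\emph{The size of the noise.} Given the past, $x_t$ is fixed and $\zeta_t$ is a centered Gaussian vector with expected squared norm
\[
\tau_t=L^{-3}\sum_j\|A_j\dot b_t\|^2=L^{-3}\sum_I|I|\,\|\dot b_{t,I}\|^2 .
\]
The sets with $|I|\le L$ contribute at most $L^{-2}\|\dot b_t\|^2$. On the sets with $|I|>L$, Lemma~\ref{lem:fourier}(c) shows that $J_{t,j}$ has squared norm at most $4Cp_{t,j}^2\rho^L$. So on these sets each column of $J_t$, and also $\phi_t$, has squared norm at most $\rho^L$. By Cauchy--Schwarz, these sets contribute at most $N(N+1)\rho^L(1+\|\dot v_t\|^2)$. Thus
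\begin{equation}\label{eq:tau}
\tau_t\le L^{-2}\|\dot b_t\|^2+e^{-L}(1+\|\dot v_t\|^2).
\end{equation}

\emph{The bound in expectation.} By~\eqref{eq:step}, \eqref{eq:tau} and $\|\phi_t\|\le1$,
\[
\E\|\dot v_{t+1}\|^2+\tfrac12\E\|\dot b_t\|^2\le(1+e^{-L})\,\E\|\dot v_t\|^2+2 .
\]
As $\dot v_1=0$, induction gives $\E\|\dot v_t\|^2=O(T)$. Summing over $t$ then gives the first claim.

\emph{The bound with high probability.} Apply Lemma~\ref{lem:direct}, Fact~\ref{fact:tails}(b), and Fact~\ref{fact:tails}(a) with $\kappa=4L/B$. With probability $1-O(Te^{-L})$, for all $t$,
\[
\sum_{s\le t}\|\phi_s\|^2\le\frac B4,\qquad\|\zeta_t\|^2\le5L\tau_t,\qquad\sum_{s\le t}2\langle x_s,\zeta_s\rangle\le\frac{8L}B\sum_{s\le t}\|x_s\|^2\tau_s+\frac B4 .
\]
On this event, suppose inductively that $\|\dot v_s\|^2\le B$ for all $s\le t$. Then $\|x_s\|^2\le2B$ by~\eqref{eq:lms}. Summing~\eqref{eq:step} and using~\eqref{eq:tau},
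\[
\|\dot v_{t+1}\|^2+\frac34\sum_{s\le t}\|\dot b_s\|^2\le\frac B2+21L\sum_{s\le t}\tau_s\le\frac B2+\frac{21}L\sum_{s\le t}\|\dot b_s\|^2+42LTe^{-L}B .
\]
So $\|\dot v_{t+1}\|^2+\frac12\sum_{s\le t}\|\dot b_s\|^2\le B$, which completes the induction and the proof.
\end{proof}

\subsection{The Score of the Transcript}

\begin{lemma}\label{lem:score}
The score $W=\dot\pi_\lambda/\pi_\lambda$ satisfies $\E W^2\le T$. With probability $1-O(Te^{-L})$, it satisfies $|W|\le2L^{-2}\sqrt B$.
\end{lemma}
\begin{proof}
Let $\ell_t=\psi'(u_t)\dot u_t/\psi(u_t)$ where $u_t>0$, and $\ell_t=0$ elsewhere. By~\eqref{eq:density}, $W=\sum_tW_t$ with
\[
W_t=L^{-3}\langle\dot b_t,Z_t\rangle+\sum_{\omega\in O_t}\ell_t(\omega)-\int\ell_t\,\psi(u_t).
\]
Given the past, the Gaussian and Poisson parts are independent and centered. Since $\dot u_t=\dot b_{t,\emptyset}$, the bounds~\eqref{eq:psi} show that the Poisson part has variance
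\[
\int\ell_t^2\,\psi(u_t)\le(L+1)^2\int\frac{\psi(u_t)}{u_t^2}\,\dot u_t^2\le2\gamma(L+1)^2\|\dot u_t\|^2\le3L^{-6}\|\dot b_t\|^2 .
\]
So $\E W^2\le4L^{-6}\,\E\sum_t\|\dot b_t\|^2\le T$ by Lemma~\ref{lem:indirect}.

For the tail bound, let $\kappa=\pm L^3/\sqrt B$, and let $E_t$ be the event that $|\kappa\ell_t(\omega)|\le1$ for all $\omega\in O_t$. For every real $x$ we have $e^x\mathbf 1[|x|\le1]-1-x\le x^2$. The exponential formula for Poisson processes therefore gives
\[
\E\big[\mathbf 1_{E_t}e^{\kappa W_t}\bigm|\text{past}\big]\le\exp\big(4\kappa^2L^{-6}\|\dot b_t\|^2\big)=\exp\big(4\|\dot b_t\|^2/B\big).
\]
Thus $\prod_t\mathbf 1_{E_t}\exp(\kappa W_t-4\|\dot b_t\|^2/B)$ has mean at most $1$. Apply Markov's inequality for both signs of $\kappa$. Outside an event of probability $2e^{-L}$, if all $E_t$ occur and $\sum_t\|\dot b_t\|^2\le2B$, then $|W|\le(L+8)/|\kappa|\le2L^{-2}\sqrt B$.

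It remains to check the events $E_t$. Parseval's identity for the $[0,1]$-valued function $S\mapsto f(S)(\omega)$ gives $\sum_j(p_j\,\partial_jF(p)(\omega))^2\le q$, and also $|\partial_iF(p)(\omega)|\le1$. So on the event of Lemma~\ref{lem:indirect},
\[
|\dot u_t(\omega)|\le\sqrt q\,\|\dot v_t\|+q\le2L^{-5}\sqrt B\quad\text{for all }\omega.
\]
By~\eqref{eq:psi}, the expected number of $\omega\in O_t$ with $u_t(\omega)<1/12$ is at most $3^{-L}$. Every other $\omega$ has $|\ell_t(\omega)|\le12(L+1)|\dot u_t(\omega)|\le L^{-3}\sqrt B$. Hence all $E_t$ occur with probability $1-O(Te^{-L})$.
\end{proof}

\subsection{Putting It Together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:priv}]
Let $E$ be any event of transcripts. The density $\pi_\lambda$ is Lipschitz in $\lambda$ for each transcript, and $\E_\lambda|W|\le\sqrt T$. By Fubini's theorem, $\mathbb P_\lambda(E)$ is absolutely continuous on $[0,1]$, with derivative $\E_\lambda[\mathbf 1_EW]$ almost everywhere. By Lemma~\ref{lem:score} and Cauchy--Schwarz,
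\[
\Big|\frac{d}{d\lambda}\mathbb P_\lambda(E)\Big|\le2L^{-2}\sqrt{B(\lambda)}\;\mathbb P_\lambda(E)+O(Te^{-L/2}).
\]
Splitting the integral at $\lambda=T^{-1/2}$ gives $\int_0^1\sqrt{B(\lambda)}\,d\lambda\le2+\sqrt{2L}\ln T\le L^{3/2}$. So the coefficient of $\mathbb P_\lambda(E)$ integrates to at most $2L^{-1/2}\le0.1$. Gr\"onwall's inequality, applied in both directions, yields $\mathbb P_1\approx_{0.1,\,e^{-L/3}}\mathbb P_0$.

The output is a post-processing of the transcript. Two datasets that differ only in record $i$ give the same output law at $\lambda=0$, and the theorem follows.
\end{proof}

\section{Accuracy Analysis}

Suppose that $\cA$ is $(m,\eta,\alpha)$-robust for $(P,h)$, and let $\bar\alpha=503\alpha$. We may assume $\bar\alpha\le1/12$, since otherwise Theorem~\ref{thm:sample} is trivial. Call an input $X'\in\mathcal X^N$ \emph{regular} if it is an $(\eta/200)$-corruption of some $X$ satisfying
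\[
\E_{\mathbf j}[\mathrm{err}(X_{\mathbf j})]\le500\alpha,
\]
where $\mathbf j$ is a uniformly random sequence of $M$ distinct indices.

\begin{theorem}\label{thm:acc}
On a regular input, the output law of Algorithm 1 is within total variation distance $0.02$ of a mixture of laws $Q^K$ with $\dtv(Q,h)\le6\bar\alpha$.
\end{theorem}

We show that the hypotheses are accurate as long as the weights have moved little, and that the weights move little as long as the hypotheses are accurate. Let $\chi(y,z)=\mathbf 1[z\le h(y)]$.

\begin{lemma}\label{lem:good}
If the input is regular and $\|v_t\|_1\le\eta N/1200$, then $\|u_t-\chi\|_1\le2\bar\alpha$ and $\tr G_t\le2\rho\bar\alpha$.
\end{lemma}
\begin{proof}
Generate $S\sim\mu_{p_t}$ as $S_0\setminus R$. Here $S_0$ contains each $j$ with probability $q$, and $R$ independently contains each $j$ with probability $1-e^{v_{t,j}}\le|v_{t,j}|$. By Fact~\ref{fact:tails}(c), $|R|\le\eta N/200$ except with probability $\alpha$. In that case $|S|$ has mean at least $2M$, so $|S|\ge M$ except with probability $e^{-M/4}\le\alpha$.

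When $|S_0|\ge M$, draw a uniform sequence $\mathbf j$ of $M$ distinct elements of $S_0$. Conditioned on $|S_0|\geq M$, it is uniform among all such sequences in $[N]$ and independent of $R$. When $|S|\ge M$, replace its entries in $R$ by uniformly chosen unused elements of $S$. By symmetry the result $\mathbf j'$ is a uniform sequence from $S$, so we may take $\Hyp(S)=\cA^*(X'_{\mathbf j'})$.

At most $\eta N/100$ indices are corrupted or lie in $R$. By Fact~\ref{fact:tails}(c), $\mathbf j$ contains at most $\eta M/10$ of them, except with probability $2^{-\eta M/10}\le2^{-L/10}\le\alpha$. Then $X'_{\mathbf j'}$ is an $(\eta/10)$-corruption of $X_{\mathbf j}$. By Lemma~\ref{lem:amp} and regularity, $\E\,\dtv(\Hyp(S),h)\le\bar\alpha$.

The regions under two densities $g$ and $h$ differ in a set of measure $2\dtv(g,h)$. So $\E\|f(S)-\chi\|_1\le2\bar\alpha$, which gives the first claim. Since $|f(S)-\chi|\le1$, we also have $\Var_{p_t}(f)\le\E\|f(S)-\chi\|^2\le2\bar\alpha$, and Lemma~\ref{lem:fourier}(b) gives the second.
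\end{proof}

\begin{lemma}\label{lem:weights}
With probability $0.99$, we have $\|v_{t+1}\|_1\le T\max_{k\le t}\tr G_k$ for all $t\le T$.
\end{lemma}
\begin{proof}
Unrolling Step 3 gives
\[
|v_{t+1,j}|=\max\Big\{0,\ \max_{s\le t}\sum_{k=s}^t\Big(\tfrac12G_{k,jj}-\tfrac1T-w_{k,j}\Big)\Big\}.
\]
Write $w_k=w'_k+\xi_k$, with covariances $L^{-3}G_k$ and $\sigma^2\mathbb I$. For each $j$ and each window $[s,t]$, of length $\Delta=t-s+1$, apply Fact~\ref{fact:tails}(a) with $\kappa=2TL/\Delta$. Except with probability $O(NT^2e^{-L})$, all $|\xi_{k,j}|\le1/(2T)$ and every window satisfies
\[
-\sum_{k=s}^tw'_{k,j}\le\frac{T}{L^2\Delta}\sum_{k=s}^tG_{k,jj}+\frac\Delta{2T}.
\]
The drift $1/T$ absorbs the last term and the $\xi_{k,j}$. Since $\Delta\ge t-k+1$ for $k$ in the window,
\[
|v_{t+1,j}|\le\sum_{k\le t}G_{k,jj}\Big(\frac12+\frac{T}{L^2(t-k+1)}\Big).
\]
Sum over $j$, and use $(1+\ln T)/L^2\le1/2$.
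\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acc}]
Our choice of $q$ gives $q\alpha K\le L^{-20}\eta M/q\le L^{-20}\eta N$. Therefore
\[
2\rho\bar\alpha T=O(L^{17}q\alpha K)\le\eta N/1200 .
\]
On the event of Lemma~\ref{lem:weights}, induction on $t$ now shows that Lemma~\ref{lem:good} applies in every round.

The weights do not depend on the kept points. So, conditioned on all the weights, the kept points form a Poisson process with intensity $\Psi=\sum_t\psi(u_t)$. Conditioned also on their number, they are i.i.d.\ with density $\Psi/\int\Psi$. By~\eqref{eq:psi} and $u_t(1-u_t)\le|u_t-\chi|$,
\[
\|\psi(u_t)/\gamma-\chi\|_1\le\|u_t-\chi\|_1+2\int u_t(1-u_t)\le6\bar\alpha .
\]
Hence $\|\Psi/(\gamma T)-\chi\|_1\le6\bar\alpha$, and $\Psi/\int\Psi$ is within total variation distance $6\bar\alpha$ of $\chi$. The $y$-marginal of $\chi$ is $h$. Finally, $\int\Psi\ge\gamma T/2=50K$, so at least $K$ points are kept with probability $0.99$.
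\end{proof}

\section{Putting It All Together}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Take $n=\lceil2N/\eps\rceil$, and run the algorithm of Lemma~\ref{lem:mc} on $N$ records chosen without replacement. Since $N=O(L^{11}(m+\sqrt{mK\alpha/\eta}))$, the sample size and running time are as stated. By Theorem~\ref{thm:priv} and Lemma~\ref{lem:mc}, the inner algorithm is $(0.22,O(e^{-L/3}))$-DP, hence $(1,\delta)$-DP. Fact~\ref{fact:sub} gives privacy.

The clean versions of the chosen records have law $P^N$, and on average at most $c\eta N$ of them are corrupted. For $c\le1/20000$, two applications of Markov's inequality show that the chosen records are regular with probability $0.98$. Theorem~\ref{thm:acc} and Lemma~\ref{lem:mc} each contribute at most $0.02$ more in total variation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
Apply Theorem~\ref{thm:sample} to the $(m',\eta',c\eta)$-robust learner with $K=m$, and run the $(m,\eta,\alpha)$-robust learner on the result. Privacy follows by post-processing. For small $c$, each $Q$ in the mixture has $\dtv(Q,P)\le\eta/100$. By coupling and Markov's inequality, a sample from $Q^m$ is an $\eta$-corruption of a sample from $P^m$ with probability $0.99$. The total failure probability is at most $0.1+0.01+0.1<1/4$.
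\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:param}]
We use the following result of~\cite{DKK17}. For some constant $\eta_0>0$, there is a polynomial-time algorithm that takes an $\eta_0$-corruption of $K=O(d\log 2d)$ samples from a distribution with covariance at most $s^2\mathbb I$, and finds its mean to within $O(s)$ with probability $9/10$.

Let $\alpha=c\eta_0$ and $s=r/\alpha$. Turn the given estimator $\hat\theta$ into a learner that returns $\cN(\hat\theta,s^2\mathbb I)$. This learner is $(m,\eta,\alpha)$-robust for the target $h=\cN(\theta(P),s^2\mathbb I)$, since the distance between the two Gaussians is at most $\|\hat\theta-\theta(P)\|/s$. Draw $K$ private samples by Theorem~\ref{thm:sample} and estimate their mean robustly. As in the previous proof, the error is $O(s)=O(r)$ with probability $3/4$.
\end{proof}

\section{Lower Bounds for General Reductions}\label{sec:lb}

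Optimality follows from two fingerprinting bounds in~\cite[Section 6.1]{KLSU19}. Let $\mathcal P_d$ be the class of product distributions on $\{\pm1\}^d$ with mean in $[-1/3,1/3]^d$. First, learning $\mathcal P_d$ privately to a small constant distance in total variation takes $\Omega(d/(\eps\log d))$ samples. Second, an $(\eps,\frac3{64n})$-DP estimator of the mean with values in $[-1/3,1/3]^d$ and mean squared error at most $a^2\le d/54$ on all of $\mathcal P_d$ needs $n\ge d/(72a\eps)$.

\begin{proposition}
Let $d\geq 2$, and consider $(\eps,\delta)$-DP algorithms on $n$ samples with $\delta\le c/(n\log d)$, regardless of running time.
\begin{enumerate}
\item[(a)] The class $\mathcal P_d$ has robust learners with $m=O(d)$ at every constant accuracy, but learning it privately to a small constant error requires $n=\Omega(m/(\eps\log m))$.
\item[(b)] For all sufficiently large $m\le d$, the mean of a member of $\mathcal P_d$ can be estimated to error $r=\Theta(\sqrt{d/m})$ from $m$ samples with a constant fraction of corruptions. Private estimation to error $O(r)$ with probability $3/4$ requires $n=\Omega(\sqrt{md}/(\eps\log d))$.
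\end{enumerate}
\end{proposition}
\begin{proof}
For (a), the sets $\{P>P'\}$ are halfspaces, so the minimum-distance estimator applies with $V\le d+1$. The lower bound is the first one above.

For (b), the covariance is at most $\mathbb I$, so the trimmed mean of~\cite{LM21} has error $O(\sqrt{d/m}+\sqrt\eta)=O(\sqrt{d/m})$. Given a private estimator with error $r'=O(r)$, run it on $O(\log d)$ disjoint datasets. Select an estimate within $2r'$ of more than half of the estimates, and project it onto $[-1/3,1/3]^d$. The result is private, and has error at most $3r'$ except with probability $1/d$. Its mean squared error is $O(r^2)$, which is at most $d/54$ for large $m$. The second bound above gives $n\log d=\Omega(d/(r\eps))$.
\end{proof}

\end{document}
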